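\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{open}{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{note}[definition]{Note}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\up}{\operatorname{up}}
\newcommand{\down}{\operatorname{down}}
\newcommand{\Hi}{\operatorname{Hi}}
\newcommand{\Lo}{\operatorname{Lo}}

\title{On the Nonexistence of Solutions\\ to the Discrete Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In 1989, DiPerna and Lions proved that the Boltzmann equation has a global
solution for every initial state with finite mass, second moments and entropy.
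For gases with finitely many velocities, the corresponding question has remained
open in more than one space dimension. We show that in three dimensions the
answer is no. We construct a model with reversible elastic collisions and a
compactly supported initial state, lying in $L^p$ for all $p<2$, that has no
solution on any time interval. This excludes weak solutions, as well as
renormalized and mild solutions that obey the local conservation laws. The proof
treats collisions as binomials that preserve atoms, and uses the conservation of
atoms to force every solution to carry out an impossible computation.
\end{abstract}

\section{Introduction}
Gases whose particles take only finitely many velocities have been studied
intensively since Broadwell's paper of 1964~\cite{Bro}, and their general theory
is due to Gatignol~\cite{Gat}. Such a gas obeys the \emph{discrete Boltzmann
equation}: each density is transported with its own velocity, and collisions
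proceed by the law of mass action. The basic question about this equation is
whether large initial states have solutions; see the survey~\cite{PI}.

In one space dimension, global existence is known through the work of
Tartar~\cite{Tar}, Bony~\cite{Bo1} and others. In several dimensions it is known
for suitably small data~\cite{Bo2}, and Bressan and Fonte~\cite{BF} have
restricted the ways in which the planar Broadwell model could blow up. But a
solution that blows up may well continue in a weaker sense. For a continuum of
velocities, smooth solutions can become singular~\cite{JSWZZ}, and yet
renormalized solutions exist for all time, by the theorem of DiPerna and
Lions~\cite{DL}. That theorem rests on velocity averaging, which is unavailable
for finitely many velocities. Arkeryd and Nouri~\cite{AN} overcame this
difficulty for stationary problems in the plane. As far as we know, the
literature has neither an analogue of the DiPerna--Lions theorem for the discrete
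evolution problem in several dimensions, nor an initial state without a solution.

We prove that there is no such analogue in three dimensions. Our example
(Theorem~\ref{main}) has the following features.
\begin{enumerate}
\item The velocities are distinct points of $\Z^3$. Collisions are binary,
reversible and elastic, and all rate constants equal $1$. In particular, the
$H$-theorem holds.
\item The gas is a mixture of components with equal particle masses. Its only
collision invariants are the numbers of particles of each component, momentum and
energy.
\item The initial state has compact support, and is at most a constant divided by
the distance to a line. It therefore has finite mass and entropy.
\item No solution exists, even for a short time.
\end{enumerate}

Our starting point is the theory of event-systems of Adleman, Gopalkrishnan,
Huang, Moisset and Reishus~\cite{AGHMR}. They represent reactions by binomials,
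and show that when the binomials preserve atoms, the resulting conservation laws
control trajectories that cannot otherwise be
followed~\cite[Lemma~6.3 and Theorem~6.1]{AGHMR}. We apply this idea to species
that move. If all species containing a given atom have nearly the same velocity,
then conservation of that atom confines every solution, however rough, to narrow
beams. We arrange the beams into an infinite sequence of circuits accumulating at
time zero. Each circuit receives a function of one variable. If that function
oscillates on a fine scale, the circuit preserves the oscillation; if not, it
creates one. Since there is no first circuit, the output must oscillate on all
scales at once, and no measurable function does so.

Several other ideas are borrowed. Computing with collisions goes back to Fredkin
and Toffoli~\cite{FT}, and programming an evolution equation with a cascade of
rescaled circuits to Tao~\cite{Tao}. The rule ``preserve or create'' is modeled on
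Kakutani's fixed-point-free map of the Hilbert ball~\cite{Kak}.
Lemma~\ref{unique} is a discrete form of the weak--strong uniqueness of
Lions~\cite{Lio}. Estimates like Lemma~\ref{lines} are familiar for the Broadwell
model~\cite{BF}, and Lemma~\ref{bounded} uses Feller's minimal
solution~\cite{Fel}.

In Section~\ref{defs}, we define kinetic event-systems and their solutions.

In Section~\ref{kinetic}, we derive from the conservation laws four facts that
hold for all solutions.

In Section~\ref{programmable}, we restrict to one system, whose initial states
act as programs. Theorem~\ref{module} lists the operations that it performs on
small inputs. Lemma~\ref{reset} shows how to make an arbitrary input small.

In Section~\ref{without}, we choose the program and prove Theorem~\ref{main}.

\section{Definitions and Notation}\label{defs}
We write points of $\R^3$ as $y=(x,z)$, where $x\in\R^2$ is \emph{horizontal} and
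$z\in\R$ is \emph{vertical}, and we put $D_v=\partial_t+v\cdot\nabla_y$.
Statements about measurable functions are understood almost everywhere.

In an elastic collision of equal masses, the incoming and outgoing velocities
are the two diagonals of a rectangle. This suggests the following notation.

\begin{definition}[Collision]
Let $p,q,h\in\R^3$, with $p\ne q$, $h\ne0$ and $h\perp p-q$. The \emph{collision}
$[p,q;h]$ is the binomial
\[ X_pX_{q+h}-X_{p+h}X_q. \]
Its \emph{stoichiometric vector} $\gamma$ has entry $-1$ at $p$ and $q+h$, entry
$1$ at $p+h$ and $q$, and $0$ elsewhere.
\end{definition}

\begin{definition}[Kinetic event-system]
A \emph{kinetic event-system} is a finite set $V\subset\R^3$ with a set $\mathcal
E$ of collisions in $V$. Put $P_v=\sum_{e\in\mathcal E}\gamma_{e,v}\,e$. The
\emph{discrete Boltzmann equation} of the system is
\begin{equation}\label{dbe}
D_vf_v=P_v(f),\qquad v\in V.
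\end{equation}
A \emph{collision invariant} is a function on $V$ that is orthogonal to every
$\gamma_e$.
\end{definition}

The functions $1$, $v_1$, $v_2$, $v_3$ and $|v|^2$ are always collision
invariants.

\begin{definition}[Atoms]
A \emph{system of atoms} is a partition of $V$ into sets $V_\tau$ such that, in
each collision $[p,q;h]$, the velocities $p,p+h$ lie in one part and $q,q+h$ lie
in one part. We call the labels $\tau$ \emph{atoms}.
\end{definition}

Each species thus contains one atom, and each binomial preserves atoms. This is
the only feature of the atomic systems of~\cite{AGHMR} that we need. Physically,
atoms are the components of a mixture. Every system below comes with a system of
atoms.

\begin{example}
The planar Broadwell model is the single collision $[p,q;h]$ with $p=(1,1,0)$,
$q=(1,-1,0)$ and $h=(-2,0,0)$. The sets $\{p,p+h\}$ and $\{q,q+h\}$ form a system
of atoms.
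\end{example}

\begin{definition}[Solution]\label{solution}
A \emph{solution} on $[0,T)$ with initial state $f^0$ is a family of non-negative
functions $f_v\in L^1_{\rm loc}([0,T)\times\R^3)$ such that:
\begin{enumerate}
\item For each $v$ and almost every $y$, the function $t\mapsto f_v(t,y+tv)$ is
locally absolutely continuous, starts at $f_v^0(y)$, and has derivative
$P_v(f)(t,y+tv)$.
\item If $\varphi$ is the indicator of some $V_\tau$, or a coordinate of $v$, then
$\sum_v\varphi(v)D_vf_v=0$ in the sense of distributions, with initial value
$\sum_v\varphi(v)f_v^0$.
\end{enumerate}
Solutions on other time intervals are defined in the same way.
\end{definition}

\begin{note}\label{classes}
We do not assume that $P_v(f)$ is locally integrable, nor any entropy inequality.
A non-negative weak solution, for which $P_v(f)\in L^1_{\rm loc}$ and \eqref{dbe}
holds in distributions, satisfies both conditions. A renormalized solution, for
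which $D_v\log(1+f_v)=P_v(f)/(1+f_v)\in L^1_{\rm loc}$, satisfies condition~1.
Condition~2 is linear, so it passes to every weak $L^1$ limit of conservative
approximations.
\end{note}

\section{Kinetic Event-systems}\label{kinetic}
Our first lemma says that an atom can travel only with the velocities of the
species that contain it.

\begin{lemma}\label{confine}
Let $f$ be a solution. Suppose that for every $v\in V_\tau$ we have
$|v-v_\tau|\le\sigma$, and that $f_v^0$ vanishes outside a closed set $S$. Then
for $v\in V_\tau$, $f_v(t,y)=0$ wherever
$\operatorname{dist}(y-tv_\tau,S)>\sigma t$.
\end{lemma}
\begin{proof}
Let $(t_0,y_0)$ be such a point, and put
\[ \zeta(t,y)=\big(r+\sigma(t_0-t)-|y-y_0+(t_0-t)v_\tau|\big)_+ . \]
For small $r>0$, $\zeta(0,\cdot)$ vanishes on $S$. Also $D_v\zeta\le0$ for all
$v\in V_\tau$. Conservation of $\tau$ gives $\int\zeta\sum_{v\in
V_\tau}f_v\,dy\le0$, so these densities vanish near $(t_0,y_0)$.
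\end{proof}

Where a bounded solution exists, it is the only solution.

\begin{lemma}\label{unique}
Suppose that all vertical speeds are at most $1$. Let $f$ be a solution and $g$ a
bounded solution on $[t_0,t_1)$. If $f=g$ at time $t_0$ for $|z|<3-t_0$, then
$f=g$ for $|z|<3-t$.
\end{lemma}
\begin{proof}
Let $M$ bound $g$, and put $w_v=(g_v-f_v)_+$. For all $p,q$ we have
$g_pg_q-f_pf_q\le M(w_p+w_q)$. Where $w_v>0$ we also have $f_vf_r-g_vg_r\le
M|f_r-g_r|$. Since $P_v$ is a sum of terms $X_pX_q-X_vX_r$, it follows that
$D_vw_v\le C\sum_r|f_r-g_r|$ along almost every characteristic. The function
$w_v$ is bounded and the right side is locally integrable, so this holds in
distributions as well. Now $|f_v-g_v|=2w_v+f_v-g_v$, and both solutions conserve
mass. Hence
\[ \sum_vD_v|f_v-g_v|\le C\sum_v|f_v-g_v| . \]
Test against $(3-t-|z|)_+(L-t\max_V|v|-|x|)_+$, which is non-increasing along all
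characteristics. Apply Gronwall's inequality, and let $L\to\infty$.
\end{proof}

The last two lemmas concern a system with a single collision.

\begin{lemma}\label{lines}
Let $f$ be a solution with compact spatial support for a single collision, and let
$p,q$ be adjacent vertices of its rectangle. Suppose that the integrals of
$f_p^0+f_q^0$ over lines parallel to $p-q$ are at most $\mu$. Then the same is
true at later times, and
\[ \int f_p(t,y+tq)\,dt\le\mu/|p-q| . \]
\end{lemma}
\begin{proof}
The indicator of $\{p,q\}$ is an affine function on the four vertices. Therefore
$D_pf_p+D_qf_q=0$. Let $e=(p-q)/|p-q|$, let $\psi\ge0$ be smooth with compact
support, and put
\[
\Psi(y)=\int_{-\infty}^0\psi(y+se)\,ds,\qquad
\Psi_\infty(y)=\int_\R\psi(y+se)\,ds .
\]
Both $D_p$ and $D_q$ annihilate $\Psi_\infty(y-tq)$. So
$\int(f_p+f_q)\Psi_\infty(y-tq)\,dy$ is constant in time, and at most
$\mu\int\psi$. This is the first claim. Testing against $\Psi(y-tq)$, and using
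$0\le\Psi\le\Psi_\infty$, gives
$|p-q|\iint f_p\,\psi(y-tq)\,dy\,dt\le\mu\int\psi$. This is the second.
\end{proof}

The next lemma produces a bounded output from an input that need not be bounded.

\begin{lemma}\label{bounded}
Let $f$ be a solution with compact spatial support for the single collision
$[a,b;h]$. Suppose that $f^0_{a+h}=f^0_b=0$ and $f^0_{b+h}\le\nu$. Suppose that the
integrals of $f_a^0$ and $f^0_{b+h}$ over lines parallel to $a-b$ are at most
$\mu|a-b|$ and $\mu'|a-b|$ respectively, where $\mu\mu'\le\frac12$. Then
$f_b\le2\mu\nu$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lines}, the time integral of $f_a$ along characteristics of
velocity $b$ is at most $\mu$. That of $f_{a+h}$ along characteristics of velocity
$b+h$ is at most $\mu'$. Regard $f_a$ and $f_{a+h}$ as given coefficients in the
linear system
\[
D_bg=f_a\tilde g-f_{a+h}g,\qquad D_{b+h}\tilde g=f_{a+h}g-f_a\tilde g,
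\qquad (g,\tilde g)|_{t=0}=(0,f_{b+h}^0).
\]
By Fubini's theorem, the coefficients are integrable along almost every
characteristic. Absorbing the negative terms into integrating factors turns the
system into an order-preserving integral equation, of which $(f_b,f_{b+h})$ is a
solution.

Iterate this equation from zero. The iterates increase and stay below
$(f_b,f_{b+h})$. By induction they satisfy $g\le2\mu\nu$ and $\tilde
g\le\nu+2\mu\mu'\nu\le2\nu$. Their limit is a bounded solution of the linear
system. Its right sides are therefore integrable, and so $\int(g+\tilde g)\,dy$ is
constant. The integral $\int(f_b+f_{b+h})\,dy$ is also constant, with the same
initial value. Hence $(g,\tilde g)=(f_b,f_{b+h})$.
\end{proof}

\section{A Programmable Kinetic Event-system}\label{programmable}
In this section we build a fixed circuit, which we call a \emph{module}, and
repeat it on the scales $\rho^{-n}$. Put $R=10$ and $\rho=10^{R+5}$. The atoms are
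\[ A_i,\ B_i,\ C_i,\ E_i,\ S_{j,i}\quad(1\le i,j\le R),\qquad F,\ G. \]
The atoms $A_i$ carry the inputs of a module. We write $A_i^+$ for $A_i$ in its
role as an input of the next module, and we put $S_{j,0}=G$. A \emph{gate} is one
of the following ordered pairs of a \emph{source} and a \emph{target}. They are
listed in the order in which they will act.
\begin{enumerate}
\item For each $i$, the \emph{simple} gates $A_i\to B_i$ and $B_i\to C_i$. These
are the \emph{guards}.
\item The simple gate $C_2\to F$, and the \emph{shadow} gate $C_1\to F$.
\item The \emph{averaging} gate $C_1\to G$.
\item For each $j$, the following \emph{amplifying} gates: $S_{j,i-1}\to S_{j,i}$
and $C_i\to S_{j,i}$ for $i=1,\dots,R$; then $S_{j,R}\to E_j$; then
$E_j\to A_j^+$.
\end{enumerate}

We begin by drawing the circuit in time and the horizontal plane.

\begin{lemma}\label{layout}
There are rational lines $L_\tau=\{(t,x_\tau+tv_\tau)\}\subset\R\times\R^2$, one
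for each atom, with the following properties.
\begin{enumerate}
\item The $v_\tau$ are distinct. No $L_\tau$ contains the origin, and the planes
$\Pi_\tau$ spanned by $L_\tau$ and the origin are distinct.
\item Put $L_{A_j^+}=\rho L_{A_j}$. The two lines of each gate meet. The meeting
times lie in $(1,2)$ and increase strictly along the list.
\item $v_{A_i}-v_{B_i}\perp v_{B_i}-v_{C_i}$ for all $i$, and
$v_{C_1},v_{C_2},v_F$ are not collinear.
\end{enumerate}
\end{lemma}
\begin{proof}
Assign disjoint subintervals of $(1,2)$ to the gates, in order. Choose the
$L_{A_i}$ to satisfy~(1). Take the other atoms in order of appearance. Each new
line must pass through one or two points on earlier lines, at times in assigned
intervals. By~(1), such a point can be chosen off the planes of all the other
earlier atoms.

With two points, the new line then misses the origin and spans a new plane. Its
velocity depends injectively on the second point, so it can be made new.

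With one point, on $L_\tau$ say, we need only choose a new velocity off the line
$v_\tau+\R x_\tau$. For $C_i$, this velocity must lie on the line through
$v_{B_i}$ perpendicular to $d=v_{A_i}-v_{B_i}$. That is possible if $d\cdot
x_{B_i}\ne0$. Since $x_{B_i}=x_{A_i}+td$, where $t$ is the time of the gate
$A_i\to B_i$, it suffices to have chosen $v_{B_i}$ off a circle.

Finally, choose $v_{B_2}$ off one more circle, so that the line allowed for
$v_{C_2}$ misses $v_{C_1}$, and choose the point of the gate $B_2\to C_2$ off
$L_{C_1}$. Then all but at most one allowed $v_{C_2}$ make $L_{C_1}$ and $L_{C_2}$
skew. Since $L_F$ meets both, the three velocities are not collinear.
\end{proof}

Give the atoms $A_i,B_i,C_i,G,S_{j,i},E_j$ the depths $0,1,2,3,3+i,R+4$
respectively, and the radii $r_\tau=10^{\rm depth}\varepsilon$. Put
$r_F=\Lambda\varepsilon$, where $\Lambda\ge1000$ is large in terms of the angle
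between $v_{C_1}-v_F$ and $v_{C_2}-v_F$. Put $x_{A_j^+}=\rho x_{A_j}$ and
$r_{A_j^+}=\rho r_{A_j}$. In every gate the target has at least ten times the
radius of the source. We take $\varepsilon$ small enough for Lemma~\ref{isolate}
below, and we put $\sigma=\varepsilon/10$.

\begin{definition}[The system]
Identify $v_\tau$ with $(v_\tau,0)$, and put $k=(0,0,1)$. For a gate
$\tau\to\tau'$, let $a=v_\tau$ and $b=v_{\tau'}$, and let $m$ be the horizontal
rotation of $a-b$ by a right angle. The collisions of the gate are:
\begin{center}
\begin{tabular}{ll}
simple: & $[a,b;sm]$;\\
amplifying: & $[a,b;sm]$ and $[a+sm,\,b+sm+sk;\,-sm]$;\\
averaging: & $[a,\,b-sm;\,sk]$ and $[a+sk,\,b;\,sm]$;\\
shadow: & $[a,\,b-h;\,h]$, where $h$ is horizontal and $h\perp a-b+h$.
\end{tabular}
\end{center}
Here $s>0$ and $h$ are small and rational. We choose them gate by gate, so that
every velocity other than the $v_\tau$ belongs to only one gate, lies within
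$\sigma$ of $a$ or $b$, and is assigned to $V_\tau$ or $V_{\tau'}$ accordingly. In
each collision $[p,q;h]$ of the first three kinds of gate, we call $q+h$ the
\emph{fuel}.
\end{definition}

\begin{definition}[Program]
For a gate $\tau\to\tau'$, let $Q$ be the square with center $x_{\tau'}$, sides
parallel to $a-b$ and $m$, and side length $2r_{\tau'}/3$. A \emph{packet} of
module $n\ge1$, of \emph{strength} $\lambda$, is the function
\[ \rho^n\lambda(z)\,\mathbf 1_Q(\rho^nx), \]
where $\lambda:\R\to[0,K]$ is measurable. A \emph{program} specifies, for each
$n\ge1$, a packet for each fuel, and a packet of velocity $v_{A_j}$ for each gate
$E_j\to A_j^+$. Its \emph{initial state} is the sum of these packets, multiplied by
$\mathbf 1_{|z|\le3}$.
\end{definition}

The constant $K$ will be fixed in Theorem~\ref{module}. The initial state of every
program has compact support and is at most $C/|x|$. For $0\le n\le\infty$, with
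$\rho^{-\infty}=0$, define the \emph{beam}
\[
W_{\tau,n}=\{(t,x,z):|x-tv_\tau-\rho^{-n}x_\tau|\le\tfrac12\rho^{-n}r_\tau+\sigma t\}.
\]
Note that $W_{A_j^+,n}=W_{A_j,n-1}$. Thus modules with larger $n$ act earlier, and
there is no first module. Nevertheless, every solution respects the wiring.

\begin{lemma}\label{isolate}
If $\varepsilon$ is small, there are disjoint time windows, one in
$(\rho^{-n},2\rho^{-n})$ for each gate of module $n$, with the following
properties. Let $f$ be any solution whose initial state is that of a program.
\begin{enumerate}
\item The densities of atom $\tau$ vanish outside $\bigcup_nW_{\tau,n}$. For
$t\le2\rho^{-n}$, the beam $W_{\tau,n}$ is separated from the other beams of
$\tau$.
\item During the window of a gate of module $n$, the densities at the velocities of
that gate, restricted to its two beams of index $n$, form a solution for the
collisions of that gate alone.
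\item Everything else is transported freely. In particular, so are these densities
near the ends of the window.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(1) follows from Lemma~\ref{confine} and $x_\tau\ne0$. Consider a gate
$\tau\to\tau'$, and put $d=v_\tau-v_{\tau'}$. Its two lines meet and span different
planes with the origin. Hence $\det(x_\tau,d)=\det(x_{\tau'},d)\ne0$. Suppose that
$W_{\tau,n}$ and $W_{\tau',n'}$ meet at a time $t>0$, and let
$\ell=\max(\rho^{-n},\rho^{-n'})$. Then
\[ |\rho^{-n}x_\tau-\rho^{-n'}x_{\tau'}+td|\le C\varepsilon(\ell+t). \]
This gives $t\le C\ell$. Taking the determinant with $d$ then gives
$|\rho^{-n}-\rho^{-n'}|\le C\varepsilon\ell$. So $n=n'<\infty$, and $\rho^nt$ is
within $C\varepsilon$ of the meeting time in Lemma~\ref{layout}. Take slightly
larger intervals as the windows.

Outside these intersections, the binomials of the gate vanish on $f$. This
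gives~(3), and condition~1 of Definition~\ref{solution} for~(2). Freely transported
densities satisfy $D_vf_v=0$ in distributions. Subtracting them from the
conservation laws of $f$ gives condition~2.
\end{proof}

When discussing module $n$, we measure $t$ and $x$ in units of $\rho^{-n}$, and
densities in units of $\rho^n$. We leave $z$ unchanged. In these units all modules
are alike, except that vertical speeds carry a factor $\rho^{-n}$. Constants
below do not depend on $n$ or on the program.

\begin{definition}[Signal, value, run]
The \emph{signal} of a beam of atom $\tau$ is its density at the velocity
$v_\tau$. Its \emph{value} is $u(z)=\int f_{v_\tau}\,dx$, taken over the beam. The
\emph{inputs} of module $n$ are the signals of the $A_i$ before its first gate. Its
\emph{outputs} are the inputs of module $n-1$, in the units of that module.

A \emph{run} starts from bounded signals in the beams of a module, at a moment
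between two windows. It is obtained by solving the systems of the subsequent
gates one after another, in bounded functions. In a run, the packets are not cut
off at $|z|=3$.
\end{definition}

Values do not change between windows. We next describe what a gate does to small
signals. The point is that, to first order, only their values matter.

\begin{lemma}\label{gate}
Consider a gate other than the shadow gate, with $0\le\lambda(z)\le K$. Suppose
that both of its signals are at most $\delta$ at the start of its window, where
$\delta$ is small in terms of $K$. Then the run continues through the window, and
the signals stay below $C\delta$. Let $u$ be the value of the source, and put
$\theta=2r_{\tau'}/(3|a-b|)$. Up to uniform errors $C\delta^2$:
\begin{enumerate}
\item In a simple gate of strength $\lambda$, the source keeps the value
$e^{-\lambda\theta}u$, and the target gains $(1-e^{-\lambda\theta})u$.
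\item In an amplifying gate of strengths $\lambda$ and $K$, the source keeps
$Y_0(\lambda)u$, and the target gains $Y(\lambda)u$. Here $Y_0$ and $Y$ are
continuous, $\frac12\le Y_0\le1$, $Y(0)=0$ and $Y(K)\ge K\theta/2$.
\item In the averaging gate of strengths $1$ and $1$, the target gains a fixed
positive multiple of $\kappa_n*u$. Here $\kappa_n(z)=\rho^n\kappa(\rho^nz)$, and
$\kappa$ is a fixed probability density on $[0,1]$ with $\kappa\ge c_0$ on
$(0,c_0)$, for some $c_0>0$.
\end{enumerate}
If the first fuel of the gate has strength identically zero, nothing happens.
\end{lemma}
\begin{proof}
The freely moving fuels are by themselves an exact solution. The deviation from
them obeys a transport system with a bounded linear part and a quadratic part, on
a bounded time interval. Picard iteration and Gronwall's inequality show that the
deviation exists, is $O(\delta)$, and is within $O(\delta^2)$ of the solution of the
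linearized system. Densities stay non-negative because every negative term of
$P_v$ contains $X_v$.

In the linearization, $[p,q;h]$ becomes $f_p$ times the unperturbed density of the
fuel. So the linearized system describes independent source particles. A particle
of velocity $p$ jumps to $p+h$ at a rate equal to the density of the fuel, and
emits a particle of velocity $q$ as it jumps.

All source velocities of the gate have the same component along $a-b$, and so do
all its fuels. Transversally, the source beam lies well inside the fuel squares.
Therefore every source particle, wherever it starts, enters all the fuel squares of
the gate at once, and leaves them exactly $\theta$ later. This gives~(1).

In~(2), the particle jumps from $a$ to $a+sm$ at rate $\lambda(z)$, and back at
rate $K$, without changing $z$. At any time it has velocity $a$ with probability
at least $K/(K+\lambda)\ge\frac12$. The yield $Y(\lambda)$ is the expected number
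of forward jumps, which is at least $\lambda\theta/2$.

In~(3), the particle must make two jumps of rate $1$ before it emits at velocity
$b$. The time $t$ between them has the sub-probability density
$e^{-t}(1-e^{t-\theta})$ on $(0,\theta)$. During that time the particle rises by
$\rho^{-n}st$. This gives $\kappa$.

If the first fuel is absent, every monomial of the gate contains an absent
species, and free transport is the solution.
\end{proof}

Given a constant $C_*$, we say that a signal has \emph{size at most $\delta$} if
its value is at most $\delta$ and its density is at most $C_*\delta$.

\begin{theorem}\label{module}
There are $K,C_*,C_0,c,\delta_0>0$ with the following property. Let the inputs of
module $n$ have values $u_i$ and sizes at most $\delta_i\le\delta\le\delta_0$. For
each of the following operations there is a choice of packets, independent of the
inputs, for which the run passes through the module and the outputs have the
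stated values $u_j'$.
\begin{enumerate}
\item $u_j'=\lambda_j+\sum_i\lambda_{ji}u_i$, where $\lambda_{ji}(z)\in[0,2]$ and
$\lambda_j(z)\in[0,\delta]$ are given measurable functions. The errors are at most
$C_0\delta^2$, and the output densities are at most $C_*\delta/4$.
\item $u_j'=\lambda_{jj}u_j$, with constants $\lambda_{jj}\in[0,2]$. If
$\lambda_{jj}=0$, then output $j$ is exactly zero.
\item $u_1'=\kappa_n*u_1$, and $u_j'=u_j$ for $j>1$.
\item $u_1'=u_1e^{-c\lambda u_2}$ for a given $\lambda\in(0,1]$, output $2$ is
zero, and $u_j'=u_j$ for $j>2$.
\end{enumerate}
In {\rm(2)--(4)}, output $j$ has error at most $C_0\delta_j^2$ and density at most
$C_*\delta_j/4$. The one exception is $u_1'$ in {\rm(4)}, whose error is at most
$C_0\delta_1(\delta_1+\delta_2^2+\lambda^2\delta_2)$.
\end{theorem}
\begin{proof}
Give the guards strength $1$. Switch off the gates $C_2\to F$ and $C_1\to G$,
except in (4) and (3) respectively. When $F$ has no signal, the shadow gate does
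nothing.

By Lemma~\ref{gate}, the value that a beam $C_i$, or in~(3) the beam $G$, presents
to an amplifying gate is a known multiple of the desired one. The multiple is
bounded below independently of $K$. If $K$ is large, we can therefore choose the
strengths of the amplifying gates, in order, so that the chain
$S_{j,1},\dots,S_{j,R},E_j$ delivers the required combination to $A_j^+$. The packet
of velocity $v_{A_j}$ supplies $\lambda_j$. In (2)--(4) each chain is fed by only one
beam, and we switch off the other gates into it. So its error depends on that beam
alone.

Next we bound the densities. In the linearized gate $A_i\to B_i$, the density
emitted at a point is at most a constant times an integral of the input over a
line parallel to $v_{A_i}-v_{B_i}$. Hence its integrals over the perpendicular
horizontal lines are at most $Cu_i(z)$. By Lemma~\ref{layout}(3), these are exactly
the lines over which the gate $B_i\to C_i$ integrates. So the signal of $C_i$ is at
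most $C(\delta_i+C_*^2\delta_i^2)$, with $C$ independent of $C_*$. The remaining
gates multiply such bounds by constants independent of $C_*$. Choosing $C_*$
large, and then $\delta_0$ small, gives the claimed bounds.

It remains to treat the shadow gate in~(4). Give $C_2\to F$ the strength $\lambda$.
Move with the beam $F$, and let $\xi$ be the horizontal coordinate perpendicular to
$v_{C_2}-v_F$. Let $U(\xi,z)$ be the integral of the signal of $C_2$ in the other
horizontal direction. By the proof of Lemma~\ref{gate}, the signal of $F$ is
\[
\frac{\lambda+O(\lambda^2)}{|v_{C_2}-v_F|}\,U(\xi,z)\,\mathbf 1_Q+O(\delta_2^2).
\]
Since $\Lambda$ is large, every particle in the signal of $C_1$ crosses the whole
strip supporting $U$ while inside $Q$. The time integral of the signal of $F$ along
its path is therefore $c\lambda u_2(z)+O(\lambda^2\delta_2+\delta_2^2)$, for a fixed
$c>0$.

The binomial of the shadow gate is $X_aX_b-X_{a+h}X_{b-h}$. Initially
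$f_a\le C\delta_1$, $f_b\le C\delta_2$ and $f_{a+h}=f_{b-h}=0$. Picard iteration
shows that all four densities stay within $C\delta_1\delta_2$ of free transport.
Hence the signal of $C_1$ is multiplied by the exponential of minus the above
integral, up to an error $O(\delta_1^2)$. This proves~(4).
\end{proof}

We call operation~(2) with all $\lambda_{jj}=1$ an \emph{idle module}. Errors do not
accumulate when a signal is amplified or attenuated geometrically. Put
$\bar\delta=\min(\delta_0/2,1/(8C_0))$.

\begin{lemma}\label{chain}
Let a signal of value $u$ and size at most $\delta$ be multiplied, in successive
modules of type~{\rm(2)}, by factors in $[\frac12,2]$. Let
$1=\pi_0,\pi_1,\dots,\pi_J$ be the partial products, and suppose that
$\Sigma=\delta\sum_j\pi_j\le\bar\delta$. Then after $j$ modules the signal has size
at most $2\pi_j\delta$, and its value is within $8C_0\Sigma\,\pi_j\delta$ of
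$\pi_ju$.
\end{lemma}
\begin{proof}
By induction, the error divided by $\pi_j$ is at most
$\sum_{i<j}C_0(2\pi_i\delta)^2/\pi_{i+1}\le8C_0\Sigma\delta\le\delta$. The density is
at most $C_*(2\pi_{j-1}\delta)/4\le C_*\pi_j\delta$.
\end{proof}

So far we have assumed small bounded inputs. An arbitrary solution need not
provide them, and with no first module we cannot argue by induction. The guards
remove this difficulty. A \emph{reset module} is an idle module in which the gates
$B_i\to C_i$ have been weakened to a fixed strength $\nu$. On small inputs it acts
as in Theorem~\ref{module}(2), with constant factors in $(0,1)$. We write $\beta$
for the first of these factors.

\begin{lemma}\label{reset}
If $\nu$ is small, the following holds. Let $f$ be any solution for a program in
which module $n$ is a reset module, and let $f$ exist beyond time $2\rho^{-n}$. Then
the signals of $C_1,\dots,C_R$ just after the guards are bounded. The run that starts
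from them passes through the module, and its outputs have size at most
$\bar\delta/2$.
\end{lemma}
\begin{proof}
Apply Lemmas~\ref{isolate} and~\ref{lines} to the gate $A_i\to B_i$ and the pair
$b,b+sm$. At the start of the window, these two densities consist of one fuel
packet. So, whatever the input, the signal of $B_i$ afterwards has integrals at
most $C$ over lines parallel to $m$. These lines are parallel to
$v_{B_i}-v_{C_i}$. Lemma~\ref{bounded} now applies to the gate $B_i\to C_i$, with
$\mu\le C$ and $\mu'\le C\nu$. It shows that the signal of $C_i$ is at most $C\nu$.
Lemma~\ref{gate} applies to the remaining gates.
\end{proof}

\section{A Program Without Solutions}\label{without}
This section is devoted to our main result.

\begin{theorem}\label{main}
There are a kinetic event-system with $V\subset\Z^3$, a system of atoms for it,
and an initial state $f^0$, such that:
\begin{enumerate}
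\item The collision invariants are spanned by $v_1,v_2,v_3,|v|^2$ and the
indicators of the sets $V_\tau$.
\item $f^0$ has compact support, and $0\le f^0_v(x,z)\le C/|x|$. In particular,
$f^0\in L^p(\R^3)$ for $1\le p<2$.
\item For no $T>0$ is there a solution on $[0,T)$ with initial state $f^0$.
\end{enumerate}
\end{theorem}

We first turn modules into instructions on bounded measurable functions
$w_i:\R\to[0,\infty)$. An \emph{instruction} is one of the assignments
\[
w_j\leftarrow\lambda_j+\textstyle\sum_i\lambda_{ji}w_i,\qquad
w_i\leftarrow\kappa_n*w_i,\qquad
w_i\leftarrow w_ie^{-w_j}\quad(i\ne j).
\]
The coefficients are bounded, non-negative, measurable functions of $z$, and $n$ is
the index of the module that performs the convolution. A signal \emph{represents
$w$ at level $\omega$} if its value is $\omega w$.

\begin{lemma}\label{execute}
Fix a finite list of instructions on $R-1$ functions, a bound $M$, and a
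tolerance. For all small $\omega$, some block of consecutive modules carries out the
list at level $\omega$, within that tolerance in the supremum norm, on all inputs of
size at most $M\omega$. The outputs have size $O(\omega)$. The length of the block
depends on the coefficients only through their bounds, and does not depend on the
position of the block.
\end{lemma}
\begin{proof}
Instructions are Lipschitz on bounded sets, so it suffices to treat one. The first
two kinds take a number of modules independent of $\omega$, with error $O(\omega)$.
Here we use Theorem~\ref{module}(1) to copy and permute signals, and repeated
doubling to obtain large coefficients.

For the third kind, take a large integer $N$, and define $\alpha$ by
$c\alpha^{3/2}=1/N$. Place $w_i$ in position~$1$, and keep position~$2$ free. A
\emph{round} consists of three steps.
\begin{enumerate}
\item Copy $w_j$ into position $2$.
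\item Amplify the copy from level $\omega$ to level $\alpha$, by doublings and one
final factor in $[1,2]$, while the other signals idle.
\item Apply Theorem~\ref{module}(4) with $\lambda=\sqrt\alpha$.
\end{enumerate}
By Lemma~\ref{chain}, the copy reaches the value $\alpha w_j+O(\alpha^2)$, and the
other functions change by $O(\omega\log(1/\omega))$. So the round replaces $w_i$ by
\[ w_ie^{-w_j/N}+O(\alpha^2)+O(\omega\log(1/\omega)). \]
After $N$ rounds the error is $O(\sqrt\alpha)+O(N\omega\log(1/\omega))$. Choose $N$
large, and then $\omega$ small.
\end{proof}

For $0\le s<t$ and large $L$, the function $\exp(-e^{L(s+t)/2}e^{-Lw})$ takes values
in $[0,1]$. It is as close as we wish to $0$ for $w\le s$, and to $1$ for $w\ge t$.
We denote it by $\up_{s,t}(w)$. Choosing $L'$ large, and then $L$ larger, the
function $\down_{s,t}=\exp(-L'\up_{s,t})$ has the opposite behavior. Both are
computed by instructions.

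\begin{definition}[Mixed function]
Put $\Hi(w)=\{w\ge\frac34\}$ and $\Lo(w)=\{w\le\frac14\}$. We call $w$
\emph{$(p,\ell)$-mixed} if each of these sets fills at least the fraction $p$ of
every interval of length $\ell$.
\end{definition}

The next lemma builds a block whose output is always mixed, and which preserves
the two sets when its input is already finely mixed. The block cannot simply
choose between keeping and overwriting its input, because its response is
continuous. Instead it overwrites a variable portion of the line, in such a way
that only a small portion is ever in transition.

\begin{lemma}\label{stage}
There is $\omega_*>0$ with the following property. Let $\frac18\le p<p'\le\frac14$
and $n\ge0$. There are $n'>n$ and a choice of packets for the modules
$n',n'-1,\dots,n+1$, the first of which is a reset module, such that in any run:
\begin{enumerate}
\item Suppose that the outputs of the reset module have size at most
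$\bar\delta/2$. Then the run passes through the block. Its first output has size at
most $6\omega_*$, and represents at level $\omega_*$ a $(p,\rho^{-n})$-mixed function
$w'$. Its other outputs are zero.
\item Suppose that the first input has size at most $6\omega_*$ and represents at
level $\omega_*$ a $(p',\rho^{-n'})$-mixed function $w$, and that the other inputs are
zero. Then {\rm(1)} applies, and $\Hi(w)\subset\Hi(w')$ and
$\Lo(w)\subset\Lo(w')$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The block.} After the reset, halve all signals $J$ times, and put
$\omega=2^{-J}\beta\omega_*$. Let the first signal then represent $\tilde w$ at level
$\omega$. By Lemma~\ref{chain}, under the hypothesis of~(1) all sizes are at most
$M\omega$, where $M=\bar\delta/(\beta\omega_*)$ does not depend on $J$. Under the
hypothesis of~(2), the same lemma gives $|\tilde w-w|\le C\omega_*/\beta\le0.05$,
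provided that $\omega_*$ is small.

Let $\eta>0$ be small in terms of $p'-p$. Compute, in this order,
\begin{align*}
w_0&=\up_{0.4,\,0.6}(\tilde w),\\
h_+&=\kappa_{m_1}*\up_{0.6,\,0.7}(\tilde w),\qquad
h_-=\kappa_{m_2}*\down_{0.3,\,0.4}(\tilde w),\\
g&=\kappa_{m_3}*\big(\down_{p'-3\eta,\,p'-2\eta}(h_+)+\down_{p'-3\eta,\,p'-2\eta}(h_-)\big),\\
\zeta&=\up_{1+\eta,\,1+2\eta}(g/\eta+\psi),\\
w_1&=w_0e^{-5\zeta}+\chi\zeta .
\end{align*}
Fewer than $R-1$ functions need to be stored at any time. Here $m_1>m_2>m_3$ are the
modules that perform the convolutions. Put $\ell=\rho^{-m_2}/\eta$. The function
$\psi(z)$ is the fractional part of $z/\ell$. The function $\chi$ has period
$\eta\ell$, and equals $1$ on half of each period and $0$ on the other half.

By inserting a number of idle modules that depends only on $\eta$, we make the
ratios
\begin{equation}\label{ratios}
\rho^{-n'}/\rho^{-m_1},\qquad \ell/\rho^{-m_3},\qquad \rho^{-m_3}/\rho^{-n}
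\end{equation}
as small as we need in terms of $\eta$. We make the step functions accurate to
$\eta^3$. By Lemma~\ref{execute}, for large $J$ each line is also executed to accuracy
$\eta^3$. The positions $m_i$ do not depend on $\psi$ and $\chi$, so the definitions
of these two functions are not circular.

Finally, discard all signals but $w_1$, and place it in position~$1$. We have
$w_1<2.5$. Each idle module divides the bound on the size by four, until the bound on
the value takes over. So a number of idle modules independent of $J$ brings the
size below $3\omega$. Now amplify to level $\omega_*$. By Lemma~\ref{chain}, the output
has size at most $6\omega_*$, and $|w'-w_1|\le0.05$ if $\omega_*$ is small. None of the
conditions on $\omega_*$ involves $p$, $p'$ or $n$.

Call a point \emph{kept} if $g/\eta+\psi\le1+\eta$, and \emph{overwritten} if
$g/\eta+\psi\ge1+2\eta$. Then
\begin{equation}\label{switch}
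|w'-w_0|\le0.1\ \text{ at kept points},\qquad
|w'-\chi|\le0.1\ \text{ at overwritten points}.
\end{equation}

\emph{Proof of {\rm(2)}.} We have $\tilde w\ge0.7$ on $\Hi(w)$, and $\tilde w\le0.3$ on
$\Lo(w)$. The first ratio in \eqref{ratios} is small, so $\kappa_{m_1}$ and
$\kappa_{m_2}$ are within $\eta$, in $L^1$, of probability densities that are constant
on intervals of length $\rho^{-n'}$. Since $w$ is mixed, $h_\pm\ge p'-2\eta$ everywhere.
Hence $g=O(\eta^3)$, and every point is kept. The claim follows from \eqref{switch}.

\emph{Proof of {\rm(1)}.} Constants in this part depend only on $\kappa$. The second
ratio in \eqref{ratios} is small, and translation is continuous in $L^1$. So $g$ varies
by at most $\eta^2$ over each period of $\psi$. Each period therefore consists of an
initial interval $U$ of kept points, an interval of length at most $C\eta\ell$, and a
final interval $O$ of overwritten points. Any of the three may be empty.

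Let $Z=\{\min(h_+,h_-)\le p'-3\eta\}$, and put $\ell_1=c_0\rho^{-m_3}$. At a kept point
$z$ we have $g(z)\le2\eta$. The lower bound on $\kappa$ then gives
$|Z\cap(z-\ell_1,z)|\le C\eta\ell_1$. In any interval of length $\ell_1$, apply this at
kept points approaching the essential supremum of the kept points. It follows that
\begin{equation}\label{few}
\text{the kept points of $Z$ fill at most the fraction $C\eta$ of any interval of length }\ell_1 .
\end{equation}

The kernel $\kappa_{m_1}$ is supported in $[0,\eta\ell]$. Hence, for each interval $U$,
\[
(p'-3\eta)\,|U\setminus Z|\le\int_Uh_+\le|U\cap\{\tilde w\ge0.6\}|+C\eta\ell .
\]
By \eqref{switch}, the set on the right lies in $\Hi(w')$. Also by \eqref{switch}, for
each interval $O$,
\[ |O\cap\Hi(w')|\ge\tfrac12|O|-\eta\ell . \]
Sum these estimates over the periods contained in an interval of length $\rho^{-n}$.
By \eqref{few} and \eqref{ratios}, the set $\Hi(w')$ fills at least the fraction
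$p'-C\eta\ge p$ of that interval. The same argument, with $h_-$ and $\{\tilde
w\le0.4\}$, applies to $\Lo(w')$.
\end{proof}

It remains to join infinitely many of these blocks.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\frac18\le p_1<p_2<\dots<\frac14$, and put $n_1=0$. Let block $k$ be given by
Lemma~\ref{stage} with $(p,p',n)=(p_k,p_{k+1},n_k)$, and put $n_{k+1}=n'$. This defines
a program. Its initial state $f^0$ satisfies~(2).

Suppose that $f$ is a solution on $[0,T)$. Fix $k$ with $2\rho^{-n_k}<\min(T,1)$. Let
the first output of block $k$, in the solution $f$, represent the measurable function
$w$ at level $\omega_*$.

Let $N>k$. Apply Lemma~\ref{reset} to the reset module of block $N$, and start a run
from the signals that $f$ has after the guards of that module. By
Lemma~\ref{stage}(1), the run passes through block $N$, and its output represents a
$(p_N,\rho^{-n_N})$-mixed function $w_N$. By Lemma~\ref{stage}(2), applied repeatedly,
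it passes through blocks $N-1,\dots,k$, and the outputs satisfy
\[ \Hi(w_N)\subset\dots\subset\Hi(w_k),\qquad \Lo(w_N)\subset\dots\subset\Lo(w_k). \]
Apply Lemmas~\ref{isolate} and~\ref{unique} to each of the finitely many gates of this
run. They show that the run agrees with $f$ for $|z|<3-t$. Hence $w_k=w$ on $(-2,2)$.

Thus each of the disjoint sets $\Hi(w)$ and $\Lo(w)$ fills at least one eighth of every
subinterval of $(-2,2)$ of length $\rho^{-n_N}$. The function $w$ does not depend on
$N$, and $N$ is arbitrary. This is impossible at a Lebesgue density point of
$\Hi(w)\cap(-2,2)$. So (3) holds.

The velocities are rational, and a dilation of space makes them integers. To
obtain~(1), add one more atom. Its velocities are the integer points $v$ with
$L<|v|_\infty\le L'$, where $L$ exceeds all the old speeds and $L'$ is large. Add all
collisions among these. For each pair $v\ne v'$ in an old $V_\tau$, add also a collision
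$[v,q;v'-v]$ in which $q$ and $q+v'-v$ are new velocities; this is possible for large
$L'$. Give the new atom zero initial density. By its conservation law it stays absent,
and then all the new binomials vanish. So (2) and (3) persist.

Let $\varphi$ be a collision invariant. The new velocities form a union of six lattice
boxes. On each box, the unit squares force $\varphi$ to be a sum of functions of one
coordinate. The squares with vertices $v\pm e_i,\ v\pm e_j$ force all second differences
of these functions to be equal. So on each box $\varphi$ is a combination of
$1,v_1,v_2,v_3,|v|^2$, and the overlaps show that the combination is the same on all six.
Subtract it. The collisions $[v,q;v'-v]$ then show that $\varphi$ is constant on each
$V_\tau$.
\end{proof}

\section{Conclusion}
We have shown that the conservation laws and the $H$-theorem do not suffice for an
existence theory of the discrete Boltzmann equation. More precisely:
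\begin{enumerate}
\item The DiPerna--Lions theorem has no analogue for general discrete velocity
models in three dimensions, even locally in time (Theorem~\ref{main} and
Note~\ref{classes}).
\item Smallness in $L^p$, for a given $p<2$, does not help. Deleting finitely many
blocks makes that norm as small as we wish, and does not affect the proof.
\item The obstruction is oscillation. The signals that lead to the contradiction are
bounded (Lemmas~\ref{reset} and~\ref{stage}), so renormalization cannot remove it.
\end{enumerate}

Our construction has limits. It uses a specially designed mixture, an unbounded
initial state, and three dimensions: two for the circuit, and one for the function on
which the circuit acts. The following questions are not settled here.

\begin{open}
Is there an initial state of finite mass and entropy without a solution for a model in
the plane, or for a model whose only collision invariants are mass, momentum and energy?
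\end{open}

\begin{open}
Does every bounded initial state of every kinetic event-system have a solution, in the
sense of Definition~\ref{solution}, for all time?
\end{open}

\end{document}
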